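\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\St}{St}
\newcommand{\stable}[1]{\mathrm{Stable}(#1)}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ga}{\mathbb{G}_{a}}
\newcommand{\Gar}[1]{\mathbb{G}_{a(#1)}}
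\newcommand{\zz}{\mathfrak{z}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Localizations of the stable category of $BP_{*}BP$-comodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hovey proved that $\stable{E(n)_{*}E(n)}$ is a finite localization of
$\stable{BP_{*}BP}$. We determine all the finite localizations of
$\stable{BP_{*}BP}$, at every prime, by proving a thick subcategory
theorem. We also determine all the Bousfield localizations that factor
through Hovey's. There are exactly $2^{n+1+\lfloor n/(p-1)\rfloor}$ of
them, and those that are smashing are finite.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\stable{BP_{*}BP}$ be the stable homotopy category of comodules
constructed in~\cite{Hov1}. The main theorem of~\cite{Hov2} identifies
one sequence of its localizations: the finite localization $L_{n}^{f}$
away from $BP_{*}/I_{n+1}$ yields $\stable{E(n)_{*}E(n)}$. For
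$p$-local spectra, the $L_{n}^{f}$ are the only nontrivial finite
localizations~\cite{HS}. For comodules there are many more, because
$\Ext$ has non-nilpotent classes of positive cohomological degree. In
this paper we find all of them. We also find every Bousfield
localization, finite or not, that factors through some $L_{n}^{f}$.
There is no restriction on the prime or the height.

The answer is in terms of formal group laws with an action of a small
group scheme. Fix an uncountable algebraically closed field $\Omega$ of
characteristic $p$. There are three kinds of \emph{points}.
\begin{itemize}
\item For $h\geq 0$, the point $x_{h}$ is the formal group law of height
$h$, with no action.
\item For $k\geq 1$, the point $y_{k}$ is the formal group law of height
$k(p-1)$ with a faithful action of a cyclic group of order $p$.
\item Let $\E=\Spec\Omega[s^{1/p^{\infty}}]/(s^{p})$, with every
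$s^{1/p^{i}}$ primitive. The points of infinite height form the set
$\cat{V}$ of actions of $\E$ on the additive formal group law by strict
automorphisms. Such an action is a series
\[
\nu_{s}(x)=x+\sum_{j\geq 1}f_{j}(s)x^{p^{j}}\qquad\text{with}\qquad
\nu_{s}\circ\nu_{s'}=\nu_{s+s'}.
\]
\end{itemize}
A finite object $X$ of $\stable{BP_{*}BP}$ restricts at each point to a
complex of representations. Its \emph{support} $\supp X$ is the set of
points at which this complex does not vanish, in a sense made precise in
Section~\ref{sec-points}.

Call a nonempty subset of $\cat{V}$ \emph{admissible} if it is the zero
locus of finitely many polynomials over $\Fp$ in the coefficients of the
$f_{j}$, is stable under conjugation by all automorphisms of the
additive law over $\Omega$, and is stable under the rescalings
$s^{q}\mapsto c^{q}s^{q}$ for $c\in\Omega$. Let
$\cat{W}_{k}\subseteq\cat{V}$ consist of the series
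$x+s\sum_{j\geq k}c_{j}x^{p^{j}}$ with $c_{j}\in\Omega$.

\begin{main}\label{main-A}
The supports of the nonzero finite objects of $\stable{BP_{*}BP}$ are
exactly the sets
\[
\{x_{h}:h\geq a\}\cup\{y_{k}:k\geq b\}\cup Z,
\]
where $a\geq 0$ and $b\geq 1$ are integers with $a\leq b(p-1)$, and $Z$
is an admissible set containing $\cat{W}_{b}$. A finite object $X$ is in
the thick subcategory generated by a finite object $Y$ if and only if
$\supp X\subseteq\supp Y$. The finite localizations of
$\stable{BP_{*}BP}$ correspond bijectively to the unions of sets of this
form.
\end{main}

So the type of a finite object is a triple $(a,b,Z)$. Hovey's
localization $L_{n}^{f}$ is the case
$(n+1,\lceil (n+1)/(p-1)\rceil,\cat{V})$.

At bounded height we can drop all finiteness conditions. Let
\[
\cat{X}_{n}=\{x_{0},\dotsc,x_{n}\}\cup\{y_{k}:k(p-1)\leq n\}.
\]
Call $\sigma\subseteq\cat{X}_{n}$ \emph{closed} if $x_{h}\in\sigma$
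implies $x_{h+1}\in\sigma$, and $y_{k}\in\sigma$ implies
$x_{k(p-1)},y_{k+1}\in\sigma$, whenever these points lie in
$\cat{X}_{n}$.

\begin{main}\label{main-B}
The localizing subcategories of $\stable{BP_{*}BP}$ that contain
$BP_{*}/I_{n+1}$, or equivalently the localizing subcategories of
$\stable{E(n)_{*}E(n)}$, correspond bijectively to the subsets of
$\cat{X}_{n}$. Each is the class of acyclics of a homology theory. The
associated localization is smashing if and only if it is finite, and
this happens if and only if the subset is closed.
\end{main}

Hovey also considered the localization $L_{n}$ with respect to homology
with coefficients in $E(n)_{*}$, and observed that it can differ from
$L_{n}^{f}$. Our last theorem says exactly when it does. It also shows
that the bound on the height in Theorem~\ref{main-B} is necessary.

\begin{main}\label{main-C}
\begin{enumerate}
\item[(a)] The localization $L_{n}$ corresponds to the set of all
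$y_{k}$ in $\cat{X}_{n}$. Hence $L_{n}=L_{n}^{f}$ if $n<p-1$, and
otherwise $L_{n}$ is not smashing.
\item[(b)] There is a nonzero object of $\stable{BP_{*}BP}$ whose
restriction to every point is zero.
\end{enumerate}
\end{main}

We do not decide whether every smashing localization of the whole of
$\stable{BP_{*}BP}$ is finite.

The closest earlier work is that of Barthel and Heard~\cite{BH}. They
prove that $L_{n}=L_{n}^{f}$ for $n<p-1$, and they prove a weak
nilpotence theorem, which separates the heights from one another. They
leave the thick subcategory problem open, and
in~\cite[Question~4.10]{BH} they ask for its solution at a single height
divisible by $p-1$; Section~\ref{sec-finite} answers that question. At
infinite height one is working over the reduced powers in the Steenrod
algebra. For $p=2$, the nilpotence theorem there is due to
Palmieri~\cite{Pal1} and the thick subcategory theorem to
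Litterell~\cite{Lit}. For odd $p$, Palmieri~\cite{Pal2} has recently
shown that a certain sub-Hopf algebra detects nilpotence, using a
computation of Burklund, Levy, and Pstr\k{a}gowski. Our argument at
infinite height is independent of these results and works at all
primes. Lau~\cite{Lau} classifies thick ideals for finite flat
groupoids, which do not include ours.

Several of our methods are borrowed. Infinitesimal one-parameter
subgroups come from Suslin, Friedlander, and Bendel~\cite{SFB1,SFB2}.
Tensor induction of resolutions and the use of Steenrod operations to
recognize elementary groups are due to Serre~\cite{Ser1,Ser2}; the
latter was adapted to group schemes in~\cite{SFB2,Ben}. The vanishing
line argument in Lemma~\ref{lem-kernel} follows~\cite{DHS,Pal1}. Finite
objects were first built from Steinberg modules by Mitchell~\cite{Mit},
and from symmetric group idempotents by J.~Smith~\cite[Appendix~C]{Rav2}.

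We define the points and separate them in Section~\ref{sec-points}. In
Sections~\ref{sec-finite} and~\ref{sec-infinite} we show that there are
enough points, first at finite and then at infinite height.
Theorem~\ref{main-A} is proved in Section~\ref{sec-thick}, and
Theorems~\ref{main-B} and~\ref{main-C} in Section~\ref{sec-loc}.

\section{Points}\label{sec-points}

This section fixes conventions, defines vanishing at a point, and
constructs finite objects that tell the points apart.

\subsection*{Conventions}

Let $(A,\Gamma)=(BP_{*},BP_{*}BP)$ and $\cat{S}=\stable{\Gamma}$. We use
evenly graded comodules, and all subcategories are closed under internal
suspensions. Allowing odd degrees replaces $\cat{S}$ by a product of two
copies of itself and changes none of our statements.

The stable category of an Adams Hopf algebroid is the ind-completion of
the thick subcategory of the derived $\infty$-category generated by the
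dualizable comodules~\cite[Section~4]{BHV}. We write $\wedge$ for its
product, $S$ for its unit, and $\loc$ for the localizing subcategory
generated by some objects. Short exact sequences of comodules give
cofiber sequences, and filtered colimits of comodules are colimits in
the stable category. The finite objects of $\cat{S}$ are the bounded
complexes with finitely presented homology, and each is represented by a
bounded complex of dualizable comodules.

For an affine group scheme $H$ over a field, $\stable{H}$ denotes the
stable category of its coordinate ring $\OO(H)$. Its finite objects form
the bounded derived category of finite-dimensional representations. Both
$\cat{S}$ and, for unipotent $H$, $\stable{H}$ are monogenic. So their
thick and localizing subcategories are ideals.

A map of Hopf algebroids induces a symmetric monoidal functor $\rho$.
Its right adjoint $\rho_{*}$ preserves colimits, satisfies
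$\rho_{*}(\rho X\wedge Y)\cong X\wedge\rho_{*}Y$, and is conservative if
the target of $\rho$ is monogenic. For a filtered colimit of Hopf
algebroids, every finite object and every map of finite objects comes
from some stage.

A \emph{ring} is an associative algebra object, such as
$\End(X)=X\wedge DX$ for finite $X$. Since $S$ is small, a filtered
colimit of nonzero rings is nonzero. If $\theta\in\pi_{*}S$, then
$\theta^{2}$ acts as zero on $\cone\theta$, and if $\theta$ is nilpotent
on $Y$, then $Y$ is in the thick subcategory generated by
$Y\wedge\cone\theta$.

\subsection*{The definition of support}

If a group scheme $H$ acts on a $p$-typical formal group law by strict
automorphisms, we get a restriction functor $X\mapsto X|_{H}$ from
$\cat{S}$ to $\stable{H}$. Because our comodules are graded, isomorphic
actions give isomorphic functors, even when the isomorphism is not
strict.

Let $F_{0}$ be the additive law over $\Q$, let $F_{h}$ be the Honda law
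of height $h$ over $\Omega$ for $0<h<\infty$, and let $F_{\infty}$ be
the additive law over $\Omega$. Let $G_{h}$ be the group scheme of
strict automorphisms of $F_{h}$. Thus $G_{0}$ is trivial and
$G_{\infty}=\Spec\Omega[t_{1},t_{2},\dotsc]$. For $0<h<\infty$, $G_{h}$
is the pro-$p$ group of principal units in the central division algebra
$D$ over $\Q_{p}$ of invariant $1/h$.

Finite abelian subgroups of $D^{\times}$ are cyclic, and there is an
element $\zeta$ of order $p$ if and only if $h=k(p-1)$ for some $k$. In
that case $\zeta-1$ has valuation $k/h$, so
\begin{equation}\label{eq-zeta}
\zeta(x)=x+cx^{p^{k}}+\dotsb\qquad\text{with }c\neq 0.
\end{equation}
All subgroups $C$ of order $p$ are conjugate in $D^{\times}$, by the
Skolem--Noether theorem. The centralizer of $\zeta$ contains a
uniformizer of $D$, so they are already conjugate in $\Aut(F_{h})$.

The nontrivial finite quotients of $\E$ are the Frobenius kernels
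$\Gar{r}$, with coordinate $s^{1/p^{r-1}}$. On a representation of $\E$,
let $u$ be the operator given by the coefficient of $s$ in the coaction.
Then $u^{p}=0$. We say that a finite object $X$ \textbf{vanishes}
\begin{itemize}
\item at $x_{h}$, if its underlying complex of vector spaces at $F_{h}$
is acyclic;
\item at $y_{k}$, if $X|_{C}$ is perfect over $\Omega[C]$;
\item at $\nu\in\cat{V}$, if $\nu^{*}X=X|_{\E}$ is perfect over
$\Omega[u]/(u^{p})$.
\end{itemize}
The set of points at which $X$ does not vanish is $\supp X$.

For an affine group scheme $H$ over $\Omega$, the group $H^{1}(H)$
consists of the primitives in $\OO(H)$. Define
$\delta\colon H^{1}(H)\to H^{2}(H)$ by $\delta=\beta P^{0}$ for $p$ odd,
and by $\delta(m)=m^{2}$ for $p=2$. Let $\zz\subset H^{*}(\Gar{r})$ be
the radical of the ideal generated by the $\delta(s^{1/p^{i}})$ with
$i\geq 1$. This is a homogeneous prime. We need the following facts
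about finite objects of $\stable{\Gar{r}}$~\cite{SFB2,CI}. Their thick
subcategories are classified by cohomological support, the support of a
product is the intersection of the supports, and an object is perfect
over $\Omega[u]/(u^{p})$ if and only if $\zz$ is not in its support. It
follows that, for every point $z$, the finite objects vanishing at $z$
form a prime thick ideal $\cat{P}(z)$.

\begin{lemma}\label{lem-open}
Let $B$ be a Noetherian commutative ring, and let $\Lambda$ be a finite
projective $B$-algebra with local self-injective fibers. Let $X$ be a
bounded complex of $\Lambda$-modules that are finitely generated and
projective over $B$. The set of primes of $B$ at which the fiber of $X$
is perfect over the fiber of $\Lambda$ is open.
\end{lemma}

\begin{proof}
Resolve $X$ by finitely generated free $\Lambda$-modules. A sufficiently
high syzygy $N$ is $B$-projective and commutes with base change. A fiber
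of $X$ is perfect if and only if the fiber of $N$ is free. This is an
open condition, by Nakayama's lemma.
\end{proof}

\begin{lemma}\label{lem-bound}
For every $\nu\in\cat{V}$, the coefficients $f_{1},\dotsc,f_{n}$ lie in
$\OO(\Gar{n^{2}})$.
\end{lemma}

\begin{proof}
The image of $\E$ in $\Spec\Omega[t_{1},\dotsc,t_{n}]$ is trivial or
some $\Gar{r}$, so it suffices to prove that $f_{j}^{p^{j^{2}}}=0$. Let
$\ord f$ be the least exponent of $s$ in $f$, with $\ord 0=\infty$. Let
$t$ be least with $f_{t}\neq 0$. Since $\nu_{s}$ and $\nu_{s'}$ commute,
for $j\geq t$ we have
\[
\sum_{i=t}^{j}f_{i}(s)f_{t+j-i}(s')^{p^{i}}=
\sum_{i=t}^{j}f_{i}(s')f_{t+j-i}(s)^{p^{i}}.
\]
Taking $j=t$ and comparing orders in $s'$ gives $f_{t}^{p^{t}}=0$.

Now let $j>t$ and $q=p^{t}\ord f_{j}$. Suppose that $q<p$ and that
$q<\ord f_{i}$ for all $i<j$. The coefficient of $(s')^{q}$ on the left
is then a nonzero multiple of $f_{t}(s)$. On the right it is zero, since
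the term with $i=j$ vanishes. This contradiction shows that
$\ord f_{j}\geq p^{-t}\min(p,\ord f_{t},\dotsc,\ord f_{j-1})$. By
induction, $\ord f_{j}\geq p^{1-t(j-t+1)}\geq p^{1-j^{2}}$.
\end{proof}

\subsection*{Separating the points}

Let $V_{n}\subset\Gamma$ be the left $A$-span of the monomials in the
$t_{i}$ of degree at most $2(p^{n}-1)$. This is a dualizable
subcomodule. If $H$ acts on a formal group law, the kernel of its action
on $V_{n}|_{H}$ is defined by $t_{1}=\dotsb=t_{n}=0$. Indeed, the
coaction involves only $t_{1},\dotsc,t_{n}$, and the counit recovers
each of these as a matrix coefficient.

For a dualizable comodule $V$ of rank $N$, let $\St_{r}(V)$ be its Schur
functor for the partition $(p^{r}-1)(N-1,\dotsc,1,0)$. This is a nonzero
dualizable comodule whose fibers in characteristic $p$ are the $r$th
Steinberg module. That module is projective over the $r$th Frobenius
kernel of $GL_{N}$ and over
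$GL_{N}(\mathbb{F}_{p^{r}})$~\cite[II.10]{Jan}.

\begin{proposition}\label{prop-separate}
\begin{enumerate}
\item[(a)] $A/I_{n}$ vanishes exactly at the points of height less than
$n$.
\item[(b)] $B_{k}=\St_{1}(V_{k-1})$ vanishes at $y_{j}$ if and only if
$j<k$. It vanishes at each point of $\cat{W}_{1}\setminus\cat{W}_{k}$,
and at no $x_{h}$.
\item[(c)] For $\nu\in\cat{V}\setminus\cat{W}_{k}$, there is a
dualizable comodule that vanishes at $\nu$ but not at $y_{k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
At a point of height less than $n$, the restriction of $A/I_{n}$ is
zero. At any other point it is a ring that maps to $S$, and so has $S$
as a retract. This proves~(a).

For~(b), it follows from~\eqref{eq-zeta} that the group $C$ at $y_{j}$
acts trivially on $V_{k-1}$ if $j\geq k$, and faithfully if $j<k$. In
the second case its image is conjugate into $GL_{N}(\Fp)$, so $B_{k}$ is
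free over $C$. At a point of $\cat{W}_{1}\setminus\cat{W}_{k}$, the
image of $\E$ in $GL_{N}$ is $\Gar{1}$, so $B_{k}$ is again free.

For~(c), we may assume by~(b) that $\nu\notin\cat{W}_{1}$. Now
$\cat{W}_{1}$ consists of all the actions that factor through $\Gar{1}$.
So for some $n$ the image of $\E$ in $GL(V_{n})$ is $E=\Gar{r}$ with
$r\geq 2$. Let $V=\St_{r}(V_{n})$, and let $D^{i}V$ be the comodule of
symmetric tensors in $V^{\otimes i}$. We claim that $V\oplus D^{p}V$
works.

If $V$ vanishes at $y_{k}$, it is free over $C$. Then $D^{p}V$ is a
permutation module with a fixed basis element, given by an orbit of $C$.
So $V\oplus D^{p}V$ does not vanish at $y_{k}$.

At $\nu$, the representation $V$ is a sum of copies of $\OO(E)$, and so
is free over $u$. For $0<i<p$, $D^{i}\OO(E)$ is a summand of
$\OO(E)^{\otimes i}$. Expanding $D^{p}$ of a direct sum, we are left to
show that $D^{p}\OO(E)$ is free over $u$. This is a local Artinian
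algebra. Multiplication maps it equivariantly onto the subalgebra
$\OO'\subset\OO(E)$ of $p$th powers, with nilpotent kernel $J$. Each
$J^{i}/J^{i+1}$ is an equivariant $\OO'$-module, and hence a retract of
its tensor product with $\OO'$. Finally, $\OO'=\OO(\Gar{r-1})$ is free
over $u$ because $r\geq 2$.
\end{proof}

\section{Finite height}\label{sec-finite}

In this section we attach to each point of finite height a ring that
behaves like a residue field, and show that these rings generate.

Let $T_{h}=v_{h}^{-1}A/I_{h}$, where $v_{0}=p$, and let
$T_{\infty}=A/I_{\infty}$. If $\rho\colon\cat{S}\to\stable{G_{h}}$ is
restriction, then
\begin{equation}\label{eq-morava}
\rho_{*}S\text{ is a nonempty direct sum of internal suspensions of }T_{h}.
\end{equation}
To see this, factor $\rho$ through the stable category of the Hopf
algebroid $(T_{h},T_{h}\otimes_{A}\Gamma)$. The first right adjoint
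sends the unit to $T_{h}$. For $h=0$ the intermediate category is that
of graded rational vector spaces. For $0<h<\infty$ it is the stable
category of the Morava stabilizer algebra $\Sigma(h)$, by the change of
rings theorem~\cite[Section~4]{Hov2}, and
$\Omega\otimes_{K(h)_{*}}\Sigma(h)=\OO(G_{h})$~\cite[Section~6.2]{Rav1}.
So for every $h\leq\infty$ the second functor only extends scalars and
forgets the grading, which gives~\eqref{eq-morava}.

The main step is a version of Chouinard's theorem for profinite groups.
For a profinite set $Y$, we write $\OO(Y)$ for the locally constant
functions from $Y$ to $\Omega$.

\begin{proposition}\label{prop-chouinard}
Let $P$ be a $p$-adic analytic pro-$p$ group. In $\stable{P}$, the unit
lies in the localizing subcategory generated by the $\OO(P/E)$, for $E$
a finite elementary abelian subgroup.
\end{proposition}

\begin{proof}
For a finite $p$-group $Q$, the trivial module is in the thick
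subcategory generated by the $\OO(Q/E)$, by Carlson's
theorem~\cite{Car}. So it suffices to show that $S$ lies in
$\cat{L}=\loc(\OO(P/Q):Q\text{ finite})$. An equivariant module over
$\OO(P/Q)$ is coinduced from $Q$. It therefore lies in $\cat{L}$, since
$\stable{Q}$ is monogenic.

We use two facts from~\cite{DDMS}. The group $P$ has finitely many
conjugacy classes of finite subgroups, and it has an open normal uniform
subgroup $U$. The completed group algebra of $U$ is Noetherian and local
of finite global dimension. So the trivial representation of $U$ has a
finite resolution by finite sums of copies of $\OO(U)$. Tensor induction
from $U$ to $P$ gives a finite resolution of the trivial representation
of $P$. Each of its terms is an equivariant module over $\OO(Y)$, where
$Y\cong U^{P/U}$ is the $P$-set coinduced from $U$. We will show that
every equivariant $\OO(Y)$-module $M$ lies in $\cat{L}$.

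Regard $M$ as an equivariant sheaf on $Y$. Since $U$ acts freely on $Y$,
the stabilizer of $y$ is isomorphic to the stabilizer in $P/U$ of its
image in $Y/U$. So the set $Y_{i}$ of points whose stabilizer has order
at least $i$ is closed, and is empty for large $i$. Thus $M$ has a
finite filtration whose quotients are the compactly supported sections
over the $Y_{i}\setminus Y_{i+1}$. Each quotient is a filtered union of
equivariant $\OO(Y')$-modules, for $Y'$ a compact open invariant subset
of $Y_{i}\setminus Y_{i+1}$.

Such a $Y'$ is a finite disjoint union of compact sets
$P\times_{N}(Y')^{Q}$, where $Q$ has order $i$ and $N$ is its
normalizer. The group $N/Q$ acts freely on $(Y')^{Q}$. A free action of
a profinite group on a profinite set has a continuous section, so there
is an $N$-map $(Y')^{Q}\to N/Q$. This gives a $P$-map
$P\times_{N}(Y')^{Q}\to P/Q$. Hence an equivariant $\OO(Y')$-module is a
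finite sum of equivariant modules over rings $\OO(P/Q)$, and so lies in
$\cat{L}$.
\end{proof}

Let $\kappa(x_{h})=\rho_{*}S$, where $\rho$ is restriction to the
trivial group acting on $F_{h}$. Let $\kappa(y_{k})=\rho_{*}tS$, where
$\rho$ is restriction to $C$ and $tS$ is the finite localization of
$S\in\stable{C}$ away from $\Omega[C]$. These are nonzero rings. By the
projection formula, a finite $X$ vanishes at a point $z$ of finite
height if and only if $X\wedge\kappa(z)=0$.

\begin{proposition}\label{prop-kappa}
Let $z$ be a point of finite height.
\begin{enumerate}
\item[(a)] If $X\in\cat{S}$ and $X\wedge\kappa(z)\neq 0$, then
$\kappa(z)\in\loc(X)$.
\item[(b)] If $z'\neq z$ has finite height, then
$\kappa(z)\wedge\kappa(z')=0$.
\item[(c)] For $h<\infty$, $T_{h}\in\loc(\kappa(z):z\text{ has height }h)$.
\item[(d)] $S\in\loc(A/I_{n+1},T_{0},\dotsc,T_{n})$.
\end{enumerate}
\end{proposition}

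\begin{proof}
Part~(a) for $x_{h}$ holds because a complex of vector spaces is a sum
of shifts of the unit. For $y_{k}$, the object $X|_{C}\wedge tS$ is a
nonzero object of the stable module category of $C$. It is a sum of
Jordan blocks, so it has a summand $J$ of dimension prime to $p$. The
unit is a retract of $J\wedge DJ$, so $tS\in\loc(X|_{C}\wedge tS)$.
Applying $\rho_{*}$ gives
$\kappa(z)\in\loc(X\wedge\kappa(z))\subseteq\loc(X)$.

For~(b), Proposition~\ref{prop-separate} provides a finite $X$ that
vanishes at just one of the two points, say $z$. Then
$\kappa(z')\in\loc(X)$ by~(a), and $\kappa(z)\wedge X=0$.

For~(c), the case $h=0$ is~\eqref{eq-morava}. For $h>0$, the elementary
abelian subgroups of $G_{h}$ are trivial or conjugate to $C$ in
$\Aut(F_{h})$. Also, the unit of $\stable{C}$ is in
$\loc(\Omega[C],tS)$. Now push Proposition~\ref{prop-chouinard} forward
to $\cat{S}$ and use~\eqref{eq-morava}.

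Part~(d) follows by induction, since the cofiber of $A/I_{h}\to T_{h}$
is in $\loc(A/I_{h+1})$.
\end{proof}

The same proof works in $\stable{\Sigma(h)}$. When $h=k(p-1)$, it shows
that there is exactly one nonzero proper thick subcategory of finite
objects, namely those that vanish at $y_{k}$. This
answers~\cite[Question~4.10]{BH}.

\section{Infinite height}\label{sec-infinite}

We now show that the points of $\cat{V}$ detect rings over
$G=G_{\infty}$. Call a ring \textbf{countable} if its underlying object
is built from finite objects by countable colimits. In $\stable{H}$, for
$H$ a closed subgroup scheme of $G$, the homotopy of such a ring has
countable dimension over $\Omega$.

\begin{theorem}\label{thm-detect}
Let $R$ be a nonzero countable ring in $\stable{G}$. Then there are a
point $\nu\in\cat{V}$, with image $E\subseteq G$, and a ring map
$R|_{E}\to R'$ with the following property. A finite object $Y$ of
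$\stable{E}$ vanishes at $\nu$ if and only if $Y\wedge R'=0$.
\end{theorem}

The subgroups that occur in the proof need not respect the grading. We
begin with a criterion for passing to a subgroup.

\begin{lemma}\label{lem-kernel}
Let $R$ be a nonzero ring in $\stable{H}$, and let $\chi\colon H\to\Ga$
be a homomorphism. If $\delta(\chi^{p^{i}})$ is nilpotent on $R$ for all
$i\geq 0$, then $R|_{\ker\chi}\neq 0$.
\end{lemma}

\begin{proof}
Write $\OO(\Ga)=\Omega[x]$. Suppose $R|_{\ker\chi}=0$, so that
$R\wedge\OO(\chi(H))=0$. As a representation of $\chi(H)$, $\Omega[x]$
is a sum of copies of $\OO(\chi(H))$, so $R\wedge\Omega[x]=0$. Since $S$
is small, the unit $S\to R\wedge V$ is null for some $n$, where $V$
consists of the polynomials of degree less than $p^{n}$. Let
$N=V/\Omega$, and let $f\colon\Sigma^{-1}N\to S$ be the connecting map.
Then $R\wedge f$ is a split epimorphism, and therefore so is
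$R\wedge f^{\wedge m}$ for all $m$.

We claim that $f^{\wedge m}\wedge V=0$ for $m=p^{n}$. It is enough to
check this for graded representations of $\Ga$, with $x$ in weight $1$.
Let $B=\Omega[x^{p^{n}}]$. Since $V\otimes B\cong\Omega[x]$, there is an
injective resolution of $V$ with $m$th term
$V\otimes B\otimes(B/\Omega)^{\otimes m}$. That term lies in weights at
least $mp^{n}=p^{2n}$, while $N^{\otimes m}\otimes V$ lies in weights at
most $(m+1)(p^{n}-1)=p^{2n}-1$. So the group
$\Ext^{m}(N^{\otimes m}\otimes V,V)$ containing $f^{\wedge m}\wedge V$
is zero. We conclude that $R\wedge V=0$.

On the other hand, $V=U_{0}\otimes\dotsb\otimes U_{n-1}$, where $U_{i}$
consists of the polynomials in $x^{p^{i}}$ of degree less than $p$.
Differentiation in $x^{p^{i}}$ gives an extension
$0\to\Omega\to U_{i}\to U_{i}\to\Omega\to 0$, which represents a nonzero
multiple of $\delta(x^{p^{i}})$. So $\cone\delta(x^{p^{i}})$ is in the
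thick subcategory generated by $U_{i}$. It follows that
$R\wedge\bigwedge_{i<n}\cone\delta(\chi^{p^{i}})=0$. Since these classes
are nilpotent on $R$, we get $R=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-detect}]
If $R$ is nonzero on every member of a chain of closed subgroups, it is
nonzero on their intersection, because its homotopy there is the
colimit. By Zorn's lemma, there is a minimal closed subgroup scheme $E$
with $R|_{E}\neq 0$. Let $M=H^{1}(E)$, and let $F$ be the $p$th power
map on the primitives $M$.

If every $\delta(m)$ is nilpotent on $R|_{E}$, then $M=0$ by
Lemma~\ref{lem-kernel} and minimality. Since $E$ is unipotent, it is
then trivial, and we take $\nu$ trivial and $R'=R|_{E}$. So assume that
some $\ell=\delta(m)$ is not nilpotent on $R|_{E}$. We proceed in four
steps.

\emph{Step 1: the ring $R'$.} Start with the nonzero ring
$R_{0}=R|_{E}[\ell^{-1}]$ and a basis $m_{1},m_{2},\dotsc$ of $M$.
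Suppose we have a nonzero countable $R_{0}$-algebra $R_{i-1}$. The
element $\lambda=\delta(m_{i})/\ell$ is central in $\pi_{0}R_{i-1}$.
There is a $c\in\Omega$ such that $\lambda-c$ is not a unit. Otherwise
the uncountably many elements $(\lambda-c)^{-1}$ would be linearly
dependent, and a product of the units $\lambda-c$ would be zero. Hence
\[
R_{i}=R_{i-1}\wedge\End(\cone(\delta(m_{i})-c\ell))
\]
is nonzero. Let $R'$ be the colimit of the $R_{i}$. The map $\delta$ is
additive and Frobenius-semilinear. So there is a linear functional
$z\colon M\to\Omega$ such that $\delta(m)-z(m)^{p}\ell$ is nilpotent on
$R'$ for all $m$.

\emph{Step 2: separation.} Define linear functionals on $M$ by
$z_{i}(m)=z(F^{i}m)^{1/p^{i}}$. If $z_{i}(m)=0$ for all $i\geq 0$, then
Lemma~\ref{lem-kernel} shows that $R'|_{\ker m}\neq 0$. Hence
$R|_{\ker m}\neq 0$, and $m=0$ by minimality. So the $z_{i}$ span the
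dual of every finite-dimensional subspace of $M$.

\emph{Step 3: $\OO(E)$ is generated by primitives.} Let $\bar{E}$ be the
quotient of $E$ whose coordinate ring is the subalgebra
$\Sym(M)/(m^{p}-Fm)$ generated by $M$. It is a filtered limit of finite
products of groups $\Ga$, $\Gar{r}$, and $\Z/p$. So $H^{*}(\bar{E})$ is
$\Lambda(M)\otimes\Sym(\delta M)$ for $p$ odd, and $\Sym(M)$ for
$p=2$~\cite[I.4]{Jan}.

Suppose that the kernel $N$ of $E\to\bar{E}$ is nontrivial. By
unipotence, $H^{1}(N)^{\bar{E}}\neq 0$. Since $H^{1}(\bar{E})=H^{1}(E)$,
the five-term exact sequence shows that the kernel $J$ of
$H^{*}(\bar{E})\to H^{*}(E)$ contains a nonzero class
\[
e=\sum_{j}m'_{j}m''_{j}+\delta(m)
\]
of degree $2$. The ideal $J$ is closed under the Steenrod operations on
the cohomology of Hopf algebras~\cite[Section~11]{May}. Recall that
$P^{0}$ is a ring map with $P^{0}m=Fm$ and $P^{0}\delta(m)=\delta(Fm)$,
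and that $\beta P^{0}\delta(m)=0$. For $p$ odd and $i\geq 1$, the Cartan
formula and instability give
\[
\beta P^{p^{i-1}}P^{p^{i-2}}\dotsm P^{1}\beta P^{0}e=
\sum_{j}\Bigl(\delta(m'_{j})^{p^{i}}\delta(F^{i}m''_{j})-
\delta(m''_{j})^{p^{i}}\delta(F^{i}m'_{j})\Bigr),
\]
where for $i=1$ the operation is $\beta P^{1}\beta P^{0}$. For $p=2$,
the right side is the square of $Sq^{2^{i-1}}\dotsm Sq^{2}Sq^{1}e$, and
we read $P^{0}$ as $Sq^{0}$. In both cases the right side lies in $J$,
so it acts as zero on $R'$.

Consider the alternating form
\[
\omega(w,w')=\sum_{j}\bigl(w(m'_{j})w'(m''_{j})-w(m''_{j})w'(m'_{j})\bigr)
\]
on the dual of $M$. By Step~1, the class above acts on $R'$ as
$\omega(z_{0},z_{i})^{p^{i+1}}\ell^{p^{i}+1}$ plus a nilpotent. So
$\omega(z_{0},z_{i})=0$. Applying the same argument to $(P^{0})^{l}e$
gives $\omega(z_{l},z_{l+i})=0$ for all $l\geq 0$. By Step~2,
$\omega=0$.

This means that $\sum m'_{j}m''_{j}$ is zero if $p$ is odd, and is a
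square if $p=2$. So we may write $e=\delta(m)$. Then
$\delta(F^{l}m)\in J$ for all $l$, so $z_{l}(m)=0$ for all $l$, and
$m=0$. This contradicts $e\neq 0$. Hence $E=\bar{E}$.

\emph{Step 4: the point $\nu$.} For every field $K\supseteq\Omega$, the
group $G(K)$ is torsion-free. Indeed, additive power series over $K$
form a domain of characteristic $p$ under composition, in which
$(1+g)^{p}=1+g^{p}$. Since $E=\bar{E}$ is killed by $p$, it has no
nontrivial field-valued points. So every $m\in M$ is nilpotent in
$\OO(E)$, and
\[
m\longmapsto\sum_{i\geq 0}z_{i}(m)s^{1/p^{i}}
\]
is a finite sum. This map commutes with $F$, and it is injective by
Step~2. It therefore identifies $E$ with $\E$ or with one of the
quotients $\Gar{r}$. Let $\nu\colon\E\to E\subseteq G$ be the resulting
point.

Under this identification, $z(s)=1$ and $z(s^{1/p^{i}})=0$ for $i\geq1$.
A finite object $Y$ of $\stable{E}$ comes from some finite quotient
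$\Gar{r}$ of $E$. By Step~1, a homogeneous element of $H^{*}(\Gar{r})$
is nilpotent on $R'$ if it lies in $\zz$, and is invertible on $R'$
otherwise. If $Y$ vanishes at $\nu$, it is annihilated by a homogeneous
element outside $\zz$, so $Y\wedge R'=0$. If not, the product $K$ of the
cones on a finite set of generators of $\zz$ lies in the thick
subcategory generated by $Y$. Since $K\wedge R'\neq 0$, we get
$Y\wedge R'\neq 0$.
\end{proof}

\begin{corollary}\label{cor-primes}
Every prime thick ideal $\cat{P}$ of finite objects of $\cat{S}$ is
$\cat{P}(z)$ for some point $z$.
\end{corollary}

\begin{proof}
Up to isomorphism there are only countably many finite objects and maps
between them. Let $X_{1},X_{2},\dotsc$ be the finite objects not in
$\cat{P}$, let $L$ be finite localization away from $\cat{P}$, and put
\[
R=LS\wedge\End(X_{1})\wedge\End(X_{2})\wedge\dotsb.
\]
This is a countable ring, and it is nonzero because $\cat{P}$ is prime.
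If $Y\in\cat{P}$, then $Y\wedge R=0$. If $Y$ is finite and not in
$\cat{P}$, there is a ring map $\End(Y)\to R$, so $Y\wedge R'\neq 0$ for
every nonzero ring $R'$ under $R$ or under a restriction of $R$.

Suppose that $R\wedge T_{h}\neq 0$ for some finite $h$. By
Proposition~\ref{prop-kappa}(c), the ring $R'=R\wedge\kappa(z)$ is
nonzero for some $z$. By Proposition~\ref{prop-kappa}(a), a finite $Y$
vanishes at $z$ if and only if $Y\wedge R'=0$. So $\cat{P}=\cat{P}(z)$.

Otherwise, Proposition~\ref{prop-kappa}(d) shows that
$R\wedge A/I_{n}\neq 0$ for all $n$. Passing to the colimit gives
$R\wedge T_{\infty}\neq 0$, so $R|_{G}\neq 0$ by~\eqref{eq-morava}.
Theorem~\ref{thm-detect} now gives $\nu$ with $\cat{P}=\cat{P}(\nu)$.
\end{proof}

\section{The thick subcategory theorem}\label{sec-thick}

To prove Theorem~\ref{main-A}, it remains to find out which sets of
points are supports.

\subsection*{Restrictions on supports}

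\begin{proposition}\label{prop-shape}
The support of a nonzero finite object $X$ has the form described in
Theorem~\ref{main-A}.
\end{proposition}

\begin{proof}
Represent $X$ by a bounded complex of dualizable comodules. Their
coactions involve only $t_{1},\dotsc,t_{n}$, for some $n$. The homology
of $X$ is finitely presented and nonzero, so by the Landweber filtration
theorem~\cite{Lan} its support in $\Spec A$ is $V(I_{a})$ for some
finite $a$. Hence $x_{h}\in\supp X$ if and only if $h\geq a$.

Let $Z=\cat{V}\cap\supp X$. It contains the trivial action, since
$I_{a}\subset I_{\infty}$. It is stable under conjugation, and also
under rescaling, which multiplies $u$ by a scalar. By
Lemma~\ref{lem-bound}, $\nu^{*}X$ depends only on a homomorphism from
$\Gar{n^{2}}$ to $\Spec\Omega[t_{1},\dotsc,t_{n}]$. Such homomorphisms
are the points of an affine scheme of finite type over $\Fp$, with the
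coefficients of $f_{1},\dotsc,f_{n}$ as coordinates.
Lemma~\ref{lem-open} now shows that $Z$ is admissible.

If $k>n$, the group $C$ at $y_{k}$ acts trivially on the terms of $X$.
So $y_{k}\in\supp X$ for all large $k$. Also, $y_{k}\in\supp X$ clearly
implies $x_{k(p-1)}\in\supp X$. It remains to show that
$y_{k}\in\supp X$ implies both $y_{k+1}\in\supp X$ and
$\cat{W}_{k}\subseteq Z$. We apply Lemma~\ref{lem-open} to two families
over $\Omega[\lambda]$.

For the first, let $\pi$ be a uniformizer of $\Z_{p}[\zeta]$. Take the
universal $\pi$-typical formal
$\Z_{p}[\zeta]$-module~\cite[Section~21]{Haz}, and send its $k$th
generator to $\lambda$, its $(k+1)$st to $1$, and the others to $0$. The
fiber at $\lambda\neq 0$ has height $k(p-1)$, the fiber at $0$ has
height $(k+1)(p-1)$, and $\zeta$ acts on each as a strict automorphism
of order $p$. So if $X$ vanishes at $y_{k+1}$, it vanishes at $y_{k}$.

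For the second, let $h=k(p-1)$ and $q=p^{k}-1$. By~\eqref{eq-zeta}, the
operator $\zeta^{*}-1$ on $\Omega[[x]]$ raises order by at least $q$. So
\[
\zeta^{i}(x)=\sum_{m<p}\binom{i}{m}(\zeta^{*}-1)^{m}x
=x+\sum_{j\geq q}c_{j}(i)x^{j+1},
\]
where $c_{j}$ is a polynomial of degree at most $j/q$, and
$c_{q}(i)=ci$. Let
\[
H=\Spec\Omega[\lambda,s]/(s^{p}-\lambda^{q(p-1)}s),
\]
with $s$ primitive. The series
$x+\sum\lambda^{j}c_{j}(s/\lambda^{q})x^{j+1}$ has coefficients in
$\OO(H)$. It defines an action of $H$ on the formal group law
$\lambda^{-1}F_{h}(\lambda x,\lambda y)$, since the required identities
can be checked after inverting $\lambda$. Each fiber at $\lambda\neq 0$
is isomorphic to $y_{k}$. The fiber at $0$ is an action of $\Gar{1}$ on
the additive law, given by $x+sg(x)$ with $g(x)=cx^{p^{k}}+\dotsb$.

So if $y_{k}\in\supp X$, this action lies in $Z$. Conjugating it by
$\gamma\in G(\Omega)$ gives $x+sg(\gamma(x))$, and $g\circ\gamma$ runs
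through all additive series with leading term $cx^{p^{k}}$. Since $Z$ is
stable under rescaling and is defined by polynomial equations, it
contains $\cat{W}_{k}$.
\end{proof}

\subsection*{Realizing supports}

We first work over the graded Hopf algebra
$\Gamma/I_{\infty}=\Fp[t_{1},t_{2},\dotsc]$. Its graded comodules are
the representations of the full automorphism group of the additive law.

\begin{proposition}\label{prop-realize-infinite}
Every admissible set $Z$ is the support in $\cat{V}$ of a finite object
of $\stable{\Gamma/I_{\infty}}$.
\end{proposition}

\begin{proof}
We may assume $Z\neq\cat{V}$. Choose $n$ so that the equations of $Z$
involve only $f_{1},\dotsc,f_{n}$. Put $r=n^{2}$, and let $N$ be the
rank of $V_{n}$. By Lemma~\ref{lem-bound}, each $\nu\in\cat{V}$ gives a
homomorphism $\Gar{r}\to GL(V_{n})=GL_{N}$.

We need two results of~\cite{SFB1}. First, such a homomorphism has the
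form $\tau\mapsto\prod_{i<r}\exp(\alpha_{i}\tau^{p^{i}})$ for a unique
tuple $\alpha=\alpha(\nu)$ of commuting matrices with
$\alpha_{i}^{p}=0$. Second, the Frobenius twists
\[
e_{i}\in H^{2p^{i}}(GL_{N};\mathfrak{gl}_{N}^{(r)}),\qquad 0\leq i<r,
\]
of the universal classes of Friedlander and Suslin~\cite{FS} have the
following property~\cite[Theorem~5.2]{SFB1}. Modulo $\zz$, the
restriction of $e_{i}$ to $\Gar{r}$ is
$\alpha_{i}^{(r)}\delta(s)^{p^{i}}$, up to a nonzero constant that we
absorb into $e_{i}$. Here $\alpha_{i}^{(r)}$ is $\alpha_{i}$ with its
entries raised to the power $p^{r}$.

Give the entries of $\alpha_{i}$ degree $p^{i}$. The ideal of
polynomials over $\Fp$ that vanish on $\alpha(Z)$ is homogeneous,
because $Z$ is stable under rescaling. Its zero locus in $\cat{V}$ is
$Z$, because the coefficients of $f_{1},\dotsc,f_{n}$ are polynomials in
$\alpha$. If $m$ is a common multiple of the degrees of a finite set of
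generators, the part of degree $m$ has the same zero locus. Let
\[
W\subseteq\bigoplus_{p^{i_{1}}+\dotsb+p^{i_{l}}=m}
(\mathfrak{gl}_{N}^{*})^{\otimes l},\qquad 0\leq i_{j}<r,
\]
consist of the tensors over $\Fp$ whose associated polynomial vanishes
on $\alpha(Z)$. Since $Z$ is stable under conjugation and under
$\Aut(\Omega)$, and $\Gamma/I_{\infty}$ is a polynomial ring, $W$ is a
graded subcomodule.

The products $e_{i_{1}}\dotsm e_{i_{l}}$ define a map
$\theta\colon W^{(r)}\to\Sigma^{2m}S$. At any $\nu$, the representation
$W^{(r)}$ is trivial, so $\theta$ has components
$\theta_{1},\dotsc,\theta_{w}\in H^{2m}(\Gar{r})$, where $w=\dim W$.
They all lie in $\zz$ if and only if $\nu\in Z$. Let $Y\to W'$ be the
fiber of $\theta^{\wedge(w+1)}$, where $W'=(W^{(r)})^{\otimes(w+1)}$,
and let $d=\dim W'$.

The partition $(p-1)(d,d-1,\dotsc,1)$, of $q$ say, has all its hook
lengths prime to $p$. So its Young idempotent $\epsilon$ lies in
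$\Z_{(p)}[\Sigma_{q}]$. For a vector space $U$, we have
$\epsilon U^{\otimes q}\neq 0$ if and only if $\dim U\geq d$. This is
Smith's idempotent~\cite[Appendix~C]{Rav2}. We claim that
$X=\epsilon Y^{\wedge q}$ has support $Z$.

If $\nu\notin Z$, some component of $\theta^{\wedge(w+1)}$ becomes
invertible in the quotient by the objects that vanish at $\nu$. There
$Y$ is a sum of $d-1$ copies of $S$, so $X$ becomes zero.

If $\nu\in Z$, then $K=\bigwedge_{i}\cone\theta_{i}$ does not vanish at
$\nu$. Every component of $\theta^{\wedge(w+1)}$ is divisible by some
$\theta_{i}^{2}$, and so acts as zero on $K$. Hence, over $\Gar{r}$, the
map $Y\wedge K\to W'\wedge K$ is a split epimorphism. So is
$Y^{\wedge q}\wedge K\to(W')^{\otimes q}\wedge K$, and so is its retract
$X\wedge K\to\epsilon(W')^{\otimes q}\wedge K$. The target is a nonempty
sum of copies of $K$, so $X$ does not vanish at $\nu$.
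\end{proof}

\begin{corollary}\label{cor-lift}
Let $Z$ be admissible. For all sufficiently large $n$, there is a finite
$Y\in\cat{S}$ that vanishes at the points of height less than $n$ and
has $\cat{V}\cap\supp Y=Z$.
\end{corollary}

\begin{proof}
Let $X$ be as in Proposition~\ref{prop-realize-infinite}. For large $n$
it lifts to a bounded complex $X_{n}$ of dualizable
$\Gamma/I_{n}$-comodules. Let $Y$ be $\End(X_{n})$, regarded as a
complex of $\Gamma$-comodules. It is finite, and it vanishes at heights
less than $n$.

Let $\bar{Y}$ be the image of $Y$ in $\stable{\Gamma/I_{\infty}}$. There
is a ring map $\bar{Y}\to\End(X)$, so the support of $\bar{Y}$ contains
$Z$. To compute $\bar{Y}$, resolve the terms of $Y$ by a double complex
of $A$-flat comodules and reduce modulo $I_{\infty}$. Truncating in the
direction of the resolution gives a finite filtration of $\bar{Y}$ with
quotients $\Sigma^{i}\Tor_{i}^{A}(\Fp,A/I_{n})\otimes\End(X)$. So the
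support of $\bar{Y}$ is contained in $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-A}]
Every finite object is dualizable, so every thick ideal is radical. By
Balmer's theorem~\cite{Bal}, the thick ideals correspond to the unions
of supports in the space of primes. By Corollary~\ref{cor-primes}, the
points map onto that space. Since finite localizations correspond to
thick subcategories of finite objects, this proves the last two
assertions once we have the first. By Proposition~\ref{prop-shape}, it
only remains to realize a triple $(a,b,Z)$.

Take $Y$ as in Corollary~\ref{cor-lift}, with $n>b(p-1)$. The primes
$\cat{P}(\nu)$ with $\nu\in\cat{V}$ form a closed subset of the space of
primes, namely the intersection of the supports of all the $A/I_{m}$.
The primes containing $Y$ form a quasi-compact open set~\cite{Bal}. So
the set of $\cat{P}(\nu)$ with $\nu\notin Z$ is quasi-compact.

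Since $Z\supseteq\cat{W}_{b}$, Proposition~\ref{prop-separate}(c) gives,
for each $\nu\notin Z$, a dualizable comodule that vanishes at $\nu$ but
not at $y_{b}$. By quasi-compactness, a finite tensor product $V$ of
these vanishes on all of $\cat{V}\setminus Z$. It does not vanish at
$y_{b}$ or at any $x_{h}$. By Propositions~\ref{prop-separate}
and~\ref{prop-shape}, and because $a\leq b(p-1)$, the object
$V\wedge B_{b}\wedge A/I_{a}$ has type $(a,b,Z')$ with $Z'\subseteq Z$.
Its direct sum with $Y$ has type $(a,b,Z)$.
\end{proof}

\section{Bousfield localizations}\label{sec-loc}

We finish with the two theorems about objects that need not be finite.

\begin{proof}[Proof of Theorem~\ref{main-B}]
The localizing subcategories of $\cat{S}$ that contain $A/I_{n+1}$
correspond to those of $L_{n}^{f}\cat{S}$, which is
$\stable{E(n)_{*}E(n)}$ by~\cite[Theorem~C]{Hov2}. Given such a
subcategory $\cat{L}$, let
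\[
\sigma(\cat{L})=\{z\in\cat{X}_{n}:\kappa(z)\in\cat{L}\}.
\]
By parts~(c) and~(d) of Proposition~\ref{prop-kappa}, every $X$ lies in
the localizing subcategory generated by $A/I_{n+1}$ and the
$X\wedge\kappa(z)$ with $z\in\cat{X}_{n}$. Part~(a) then shows that
$\cat{L}$ is generated by $A/I_{n+1}$ and the $\kappa(z)$ with
$z\in\sigma(\cat{L})$. So $\sigma(\cat{L})$ determines $\cat{L}$.

Conversely, given $\sigma\subseteq\cat{X}_{n}$, let $\cat{L}$ be the
class of acyclics of $\bigoplus_{z\in\cat{X}_{n}\setminus\sigma}\kappa(z)$.
It contains $A/I_{n+1}$. By part~(b), and because each $\kappa(z)$ is a
nonzero ring, $\sigma(\cat{L})=\sigma$.

By Theorem~\ref{main-A}, the closed subsets of $\cat{X}_{n}$ are exactly
its intersections with supports of finite objects. So the finite
localizations correspond to the closed subsets. Moreover, the space of
primes of $L_{n}^{f}\cat{S}$ is $\cat{X}_{n}$, with these closed sets.

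Finite localization away from $Y$ kills $\kappa(z)$ if $z\in\supp Y$,
and fixes it otherwise. So the Balmer--Favi support of $\kappa(z)$ is
$\{z\}$, and the bijection just proved says that $L_{n}^{f}\cat{S}$ is
stratified in the sense of~\cite{BHS}. In a stratified category with
Noetherian spectrum, every smashing localization is
finite~\cite[Theorem~9.11]{BHS}. Since finite localizations are
smashing, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-C}]
The $L_{n}$-acyclics are the $X$ with $E(n)_{*}\otimes_{A}H_{*}X=0$.
They include $A/I_{n+1}$, and this homology theory is represented by
$\Gamma\otimes_{A}E(n)_{*}$~\cite[Section~3]{Hov2}. For $h\leq n$, the
representing object has nonzero fiber at $F_{h}$, so $\kappa(x_{h})$ is
not acyclic. On the other hand, $\kappa(y_{k})\wedge B_{k+1}=0$, and
$B_{k+1}$ is a nonzero free $A$-module. So $\kappa(y_{k})$ has no
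homology. The set of all $y_{k}$ in $\cat{X}_{n}$ is closed only when it
is empty, that is, when $n<p-1$. Part~(a) now follows from
Theorem~\ref{main-B}.

For~(b), let $N$ be the graded $\Fp$-dual of $A/p$, and let
$X=\Gamma\otimes_{A}N$. This has nonzero homology. By the projection
formula for the forgetful functor to $A$-modules, $X\wedge T_{h}=0$
whenever $\Tor^{A}_{*}(N,T_{h})=0$. For finite $h$ this holds because
$v_{h}$ acts locally nilpotently on $N$. For $h=\infty$, the $\Tor$
groups are dual to $\Ext_{A}^{*}(\Fp,A/p)$, which vanishes because
$v_{1},v_{2},\dotsc$ is an infinite regular sequence on $A/p$.
By~\eqref{eq-morava}, $X|_{G_{h}}=0$ for all $h\leq\infty$, and
restriction to any point factors through one of these functors.
\end{proof}

\end{document}
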